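\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\tom}{\tilde\omega}

\title{Corners of Mather's $\beta$-function and the distance\\
to integrability in arbitrary degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a smooth nearly integrable system
\[
H_0(p)+H_1(\theta,t,p),\qquad \theta\in\T^n,\ t\in\T,\ p\in\R^n,
\]
with $H_0$ convex and $n$ arbitrary. We prove that it has $C^\infty$ action-angle
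coordinates as soon as Mather's $\beta$-function is differentiable at rational vectors,
or as soon as the Mather sets are dense. More generally, the largest corner of $\beta$ and
the volume missed by the Mather sets are both at least the distance to integrability
raised to a power arbitrarily close to $1/2$. No genericity is assumed.

It follows that a metric on $\T^n$ which is close to a flat one and has a differentiable
stable norm is flat. It also follows that any autonomous Tonelli Hamiltonian on $T^*\T^n$
without conjugate points is smoothly integrable on an open dense set.

The proof takes the localization of minimizing orbits near a resonance, introduced by
Bernard, Kaloshin and Zhang to construct Arnold diffusion, and makes it the main step of a
Newton scheme.
\end{abstract}

\section{Introduction}

Let $H_0(p)$ be a smooth function on $\R^n$ whose derivatives of order at least two are
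bounded, and such that
\[
D^{-1}I\le \partial^2H_0\le D\,I
\]
for some $D\ge1$. We write $x=(\theta,t)\in\T^{n+1}$ and study the time-periodic Hamiltonian
\[
H(x,p)=H_0(p)+H_1(x,p),
\]
where $H_1$ is smooth with bounded derivatives. Mather's function $\beta(\omega)$ is the least
average action of an invariant measure with rotation vector $\omega$. It is convex, and for an
integrable system it is smooth. A typical perturbation opens a gap in the family of invariant
tori along each resonance, and $\beta$ acquires corners there.

The problem considered here is the converse one, for \emph{all} small perturbations.
Suppose that $\beta$ has no corner, or that no gap opens. Is the system integrable?

\subsection{Twist maps and two-dimensional tori}

For $n=1$, Mather \cite{Ma1} proved that $\beta$ is differentiable at a rational number exactly
when there is an invariant circle of periodic orbits with this rotation number. Bangert
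\cite{Ba} obtained the analogue for geodesics on $\T^2$. Together with Hopf's theorem \cite{Hopf},
it shows that a metric on $\T^2$ with a differentiable stable norm is flat. For autonomous
Tonelli Lagrangians on $\T^2$, Massart and Sorrentino \cite{MS} proved that differentiability of
$\beta$ is equivalent to $C^0$-integrability, that is, to the existence of a continuous foliation by
invariant Lipschitz Lagrangian graphs. These proofs rest on the fact that minimizers on a surface
cannot cross twice.

\subsection{Higher dimensions}

In higher dimensions there is no such order, and two questions arise.

The first is whether differentiability of $\beta$, or of the stable norm, still forces
integrability. See \cite{BIK,Ms,MS} for the relations between corners and Aubry sets. The recent
papers \cite{MNS,Ng} deal with the stable norm in codimension one, which is a different object.

The second is whether $C^0$-integrability of a smooth system implies smooth integrability. For
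Riemannian metrics it does, by the theorem of Burago and Ivanov \cite{BI}. For Finsler metrics and
Tonelli Hamiltonians, see \cite{CK,AABZ}. The closest result is due to Arcostanzo, Arnaud, Bolle and
Zavidovique \cite{AABZ}: in a $C^0$-integrable system, the leaves filled with periodic orbits are
smooth and are accumulated by KAM tori. This gives smooth leaves, but no open set in which the
foliation is smooth.

To the best of our knowledge both questions were open even for small perturbations of integrable
systems. We answer them in that setting, for every $n$. We do not settle them far from integrable
systems. What we obtain there is Theorem \ref{kam} and Corollary \ref{noconj}.

\subsection{Main results}

Let $B$ be the unit ball of $\R^n$. For an open set $\Omega$, let $\Omega_\rho$ be the set of points at
distance more than $\rho$ from the complement of $\Omega$. We denote the $C^r$ norm by $|\cdot|_r$.
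Two numbers measure the effect of the resonances in $\Omega$:
\begin{itemize}
\item $\ell(H,\Omega)$ is the supremum of the lengths of the segments contained in one of the sets
$\Omega\cap\partial\beta(\omega)$, $\omega\in\Q^n$. It is zero if $\beta$ is differentiable at rational vectors.
\item $\cV(H,\Omega)$ is the volume of $(\T^{n+1}\times\Omega)\setminus\cM(H)$, where $\cM(H)$ is the closure
of the union of all the Mather sets.
\end{itemize}
We write $H^\Psi$ for the expression of $H$ after a Hamiltonian change of variables $\Psi$; see
Section \ref{notations}.

\begin{thm}\label{main}
There are $r=r(n)$ and $\e_*=\e_*(H_0)>0$ with the following property. Let $\Omega\subset B$ be open,
let $0<\rho<1$, and let $|H_1|_r\le\e_*\rho^r$. If
\[
\ell(H,\Omega)=0\qquad\text{or}\qquad \cV(H,\Omega)=0,
\]
then there is a $C^\infty$ Hamiltonian change of variables $\Psi$, with
$|\Psi-\mathrm{id}|_5\le|H_1|_r^{1/3}$, such that $H^\Psi$ depends only on $p$ on $\T^{n+1}\times\Omega_\rho$.
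If $H$ is autonomous, so is $\Psi$.
\end{thm}

\begin{rmk}
The condition $\cV(H,\Omega)=0$ holds if invariant Lipschitz Lagrangian graphs cover almost all of
$\T^{n+1}\times\Omega$. Indeed, by the ergodic decomposition of the volume, almost every point with a bounded
orbit lies in the support of an invariant measure carried by its orbit closure. An invariant measure
carried by such a graph is minimizing. Thus, near $H_0$, $C^0$-integrability implies
$C^\infty$-integrability.
\end{rmk}

Theorem \ref{main} is the limiting case of an inequality.

\begin{thm}\label{quant}
Given $m\ge5$ and $\nu\in(0,1]$, there are $r=r(n,m,\nu)$ and $\e_*=\e_*(H_0,m,\nu)>0$ with the following
property. Let $\Omega\subset B$ be open, let $0<\rho<1$, and let $|H_1|_r\le\e_*\rho^r$. Then there are a
$C^\infty$ Hamiltonian change of variables $\Psi$, with $|\Psi-\mathrm{id}|_m\le|H_1|_r^{1/3}$, and a smooth
function $h(p)$ such that
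\[
\|H^\Psi-h\|_{C^m(\T^{n+1}\times\Omega_\rho)}\le\min\{\ell(H,\Omega),\cV(H,\Omega)\}^{2-\nu}.
\]
If $H$ is autonomous, so is $\Psi$.
\end{thm}

The exponent cannot exceed $2$, as the pendulum $\frac12|p|^2+\e\cos2\pi\theta_1$ shows. By KAM theory, the
invariant tori of a system at distance $d$ from an integrable one miss a volume $O(\sqrt d)$
\cite{Ne,Po}. Theorem \ref{quant} says that, for the tori which are graphs, \emph{every} system attains
this bound up to an arbitrarily small loss in the exponent, provided $d$ is measured after a suitable
change of variables.

\begin{cor}\label{metric}
Each flat metric on $\T^n$ has a $C^r$ neighborhood, $r=r(n)$, in which every smooth Riemannian metric
whose stable norm is differentiable at the nonzero points of $H_1(\T^n,\Z)$ is flat.
\end{cor}

The last two statements contain no smallness assumption. By a \emph{KAM torus} we mean a smooth
invariant Lagrangian graph on which the time-one map is smoothly conjugate to a Diophantine rotation.

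\begin{thm}\label{kam}
Let $H$ be a smooth time-periodic Tonelli Hamiltonian on $T^*\T^n$ having a KAM torus with rotation
vector $\omega_0$. Then either $\omega_0$ is a limit of rational vectors at which $\beta$ is not differentiable,
or a neighborhood of the torus carries $C^\infty$ action-angle coordinates. These coordinates are
autonomous if $H$ is.
\end{thm}

\begin{cor}\label{noconj}
Let $H$ be a smooth autonomous Tonelli Hamiltonian on $T^*\T^n$ without conjugate points. Then an open
dense subset of $T^*\T^n$ is covered by $C^\infty$ action-angle charts.
\end{cor}

The main idea is borrowed from Bernard, Kaloshin and Zhang \cite{BKZ}. They show that, for a
perturbation of size $\e$, weak KAM solutions are $O(\sqrt\e)$-Lipschitz. They also show that, near a
resonance, minimizing orbits stay close to the maximum of the averaged perturbation, even though
averaging only makes the remainder a small fraction of $\e$. They assume that this maximum is
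non-degenerate, and place the Aubry sets on a normally hyperbolic cylinder. We make no assumption on the
maximum and use the localization in the opposite direction: if minimizing orbits are not confined, then
the averaged perturbation is almost constant.

Other ingredients are classical. The vanishing of resonant harmonics as a condition for integrability
goes back to Poincar\'e, and estimates of these harmonics drive the local results on Birkhoff's
conjecture \cite{ADK,KS}. The link between corners and closed forms supported away from the Aubry set is
due to Massart \cite{Ms}. Newton schemes in which an a priori rigidity property removes the obstruction
at each step are due to R\"ussmann \cite{Ru} and Moser \cite{Mo}.

\subsection{Plan of the proof}

There are three steps.

{\it Step 1.} In Section \ref{sec:loc} we show that a Fourier coefficient of the perturbation which is not
negligible on its own resonance produces both a corner of $\beta$ and an open set free of Mather sets.

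{\it Step 2.} If there is no such coefficient, the cohomological equation can be solved across all the
resonances up to a small error. In Section \ref{sec:nf} we deduce a normal form on a full open set and
iterate it. This proves Theorems \ref{main} and \ref{quant}.

{\it Step 3.} In Section \ref{sec:appl} we derive the other statements.

\section{Notations and terminology}\label{notations}

Norms of derivatives are operator norms. The letter $C$ denotes constants depending only on $n$ and $H_0$,
and in Section \ref{sec:nf} also on $m$ and $\nu$. A subscript indicates any further dependence.

A Tonelli Hamiltonian is smooth, $1$-periodic in $t$, superlinear, has $\partial_p^2H>0$, and has a complete
flow. For a compactly supported invariant probability measure $\eta$ on $\T^{n+1}\times\R^n$, put
\[
\omega(\eta)=\int\partial_pH\,d\eta,\qquad A(\eta)=\int(p\cdot\partial_pH-H)\,d\eta .
\]
The function
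\[
\alpha(c)=\max_\eta\,\big(c\cdot\omega(\eta)-A(\eta)\big)
\]
is the Legendre transform of $\beta$. The Mather set $\cM_c$ is the closure of the union of the supports of
the maximizing measures. The set $\partial\beta(\omega)$ consists of the minimum points of
$c\mapsto\alpha(c)-\omega\cdot c$. By convexity, $\ell(H,\Omega)$ therefore depends only on the restriction of $\alpha$
to $\Omega$.

We use the following facts from weak KAM theory \cite{Ma2,Fa,Be1}. Here $L$ is the Lagrangian of $H$.
\begin{enumerate}
\item[{[K1]}] For each $c$ there is a weak KAM solution. It is a Lipschitz function $u$ on $\T^{n+1}$ which
satisfies $\partial_tu+H(x,c+\partial_\theta u)=\alpha(c)$ almost everywhere.
\item[{[K2]}] If a Lipschitz function $u$ on $\T^{n+1}$ satisfies $\partial_tu+H(x,c+\partial_\theta u)\le E$ almost
everywhere, then $\alpha(c)\le E$.
\item[{[K3]}] If this inequality holds with $E=\alpha(c)$, then along each orbit of $\cM_c$ we have
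$p=c+\partial_\theta u$ and $\frac{d}{dt}u=L-c\cdot\dot\theta+\alpha(c)$.
\end{enumerate}

Let $\chi(x,p)$ be smooth with compact support, and let $e$ be the variable conjugate to $t$. The time-one map
of $\chi$ has the form $(x,p,e)\mapsto(\Phi(x,p),e+f(x,p))$. We put $H^\Phi=H\circ\Phi+f$. A \emph{Hamiltonian change
of variables} is a composition of such maps, or a $C^\infty$ limit of compositions. It preserves $t$ and the
volume, and it sends the orbits of $H^\Phi$ to those of $H$. Being exact and isotopic to the identity, it
preserves $\omega(\eta)$ and $A(\eta)$. If $H$ and $H^\Phi$ are both Tonelli, we thus have (compare \cite{Be2})
\begin{equation}\label{inv}
\alpha_{H^\Phi}=\alpha_H,\qquad \Phi\big(\cM(H^\Phi)\big)=\cM(H).
\end{equation}

Let $\cH$ be the set of smooth Hamiltonians $G$ such that $G-H_0$ has bounded derivatives and
$|G-H_0|_5\le1/(4D)$. For $G\in\cH$ we always write
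\[
G=h(p)+P(x,p),\qquad P=\sum_{k\in\Z^{n+1}\setminus0}P_k(p)\,e^{2\pi ik\cdot x},
\]
so that $h$ is the average of $G$ in $x$. The Hessians $\partial^2h$ and $\partial_p^2G$ lie between $(2D)^{-1}I$ and
$2DI$. For $k=(k',k_t)\in\Z^n\times\Z$ we set
\[
\tom(p)=(\partial h(p),1),\qquad \Gamma_k=\{p:\ k\cdot\tom(p)=0\}.
\]

The next lemma is the vertical estimate of \cite[Section 5.1]{BKZ}.

\begin{lem}\label{vertical}
There is $C_0$ such that, if $G\in\cH$ and $|P|_2\le\e\le1$, then $|\alpha-h|\le\e$ and every weak KAM solution
satisfies $|\partial_\theta u|\le C_0\sqrt\e$. In particular $|p-c|\le C_0\sqrt\e$ on $\cM_c$.
\end{lem}

\begin{proof}
The bound $\alpha\le h+\e$ is [K2] with $u=0$. The bound $\alpha\ge h-\e$ follows by averaging [K1] and using Jensen's
inequality.

For the Lipschitz bound we recall the argument. We have $|\partial_{vv}L|\le C$ and
$|\partial_{\theta v}L|+|\partial_{\theta\theta}L|\le C\e$. Take a calibrated curve of duration $T=\e^{-1/2}$ ending at
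$(\theta,t)$, and add to it the affine function of time which goes from $0$ to $y$. Comparing actions gives
\[
u(\theta+y,t)\le u(\theta,t)+\xi\cdot y+C(\e T+1/T)|y|^2
\]
for some $\xi$ and all $y\in\R^n$. Taking for $y$ the basis vectors and their opposites gives $|\xi|\le C\sqrt\e$.
\end{proof}

\begin{lem}\label{local}
Let $G\in\cH$ with $|P|_2\le\e\le1$. Let $H$ be a Tonelli Hamiltonian equal to $G$ on $\T^{n+1}\times W$, where $W$ is
open. Then $\alpha_H(c)=\alpha_G(c)$ and $\cM_c(H)=\cM_c(G)$ for $c\in W_{C_0\sqrt\e}$. If $H$ satisfies the same
assumptions as $G$, then $\cM(H)$ and $\cM(G)$ coincide over $W_{3C_0\sqrt\e}$.
\end{lem}

\begin{proof}
Let $u$ be a weak KAM solution of $G$ at $c$. The values of $c+\partial_\theta u$ lie in a compact subset of $W$. By
[K2], $\alpha_H(c)\le\alpha_G(c)$. By [K3], the maximizing measures of $G$ are supported over $W$. They are therefore
invariant under $H$, with the same action, and $\alpha_H(c)=\alpha_G(c)$. Now [K3] applies to $H$ and $u$, so the
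maximizing measures of $H$ are supported over $W$ as well. Hence the two Mather sets agree.

For the last claim, a Mather set of either Hamiltonian which has a point over $W_{3C_0\sqrt\e}$ has its class
in $W_{C_0\sqrt\e}$, by Lemma \ref{vertical}.
\end{proof}

\section{Localization near a resonance}\label{sec:loc}

We put $b=20n+50$.

\begin{thm}[Localization]\label{loc}
There is $\delta_0=\delta_0(H_0)>0$ with the following property. Let $G\in\cH$ and
\[
0<\delta<\delta_0,\qquad |P|_2\le\e\le\delta^b,\qquad \e>0 .
\]
Assume that $|P_k(p_0)|\ge\delta\e$ for some $k$ with $0<|k|\le1/\delta$ and some $p_0\in\Gamma_k\cap B$. If $W$ is the ball
of center $p_0$ and radius $\delta$, then
\[
\ell(G,W)\ge\delta^{n+4}\sqrt\e\qquad\text{and}\qquad\cV(G,W)\ge\delta^{n+4}\sqrt\e .
\]
\end{thm}

This section is devoted to the proof. All inequalities are meant for $\delta_0$ small enough.

We replace $k$ by the primitive vector in its direction. Since $\Gamma_k$ is not empty, $k'\ne0$. Let $s=k\cdot x$ be
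the slow angle, and let $Z(s,p)$ be the average of $P(\cdot,p)$ over the torus $\{k\cdot x=s\}$. Then
$|\partial_sZ|\le\e$ and $|\partial_pZ|\le\e$. The function $Z(\cdot,p_0)$ has mean zero and has a Fourier coefficient of
modulus at least $\delta\e$. Its oscillation is therefore at least $\delta\e$.

Let $s_0$ be a minimum point of $Z(\cdot,p_0)$. We put $s_\pm=s_0\pm\delta/8$ and define the slab
\[
\Sigma=\{x:\ s_-\le k\cdot x\le s_+\},
\]
on which we regard $s$ as real valued. The bounds on the derivatives of $Z$ give
\begin{equation}\label{slab}
Z(s,a)\le\max Z(\cdot,a)-\tfrac38\,\delta\e\qquad\text{if } s\in[s_-,s_+]\text{ and }|a-p_0|\le\delta/4 .
\end{equation}

\subsection{Avoiding the additional resonances}

Put $Q=\delta^{-5}$ and $\gamma=\delta^{5n+8}$. Let $\Delta$ be the open disc of center $\partial h(p_0)$ and radius
$\delta/(16D)$ in the hyperplane $\{k'\cdot\omega+k_t=0\}$. We call $\omega\in\Delta$ \emph{good} if
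\[
|l\cdot(\omega,1)|>2\gamma\qquad\text{for all }l\in\Z^{n+1}\setminus\Z k\text{ with }|l|\le Q .
\]

\begin{lem}\label{good}
The good frequencies form a relatively open subset of $\Delta$ of at least half its measure. In particular,
some of them are rational.
\end{lem}

\begin{proof}
Let $l=(l',l_t)\notin\Z k$. If $l'$ is parallel to $k'$, then $l\cdot(\omega,1)$ is constant on $\Delta$. It is a nonzero
rational number with denominator at most $|k'|$, so its modulus is at least $\delta>2\gamma$. This covers the
case $n=1$, in which $\Delta$ is a point.

Otherwise the component of $l'$ orthogonal to $k'$ has length at least $1/|k'|\ge\delta$. Then $l$ excludes a
fraction at most $C\gamma\delta^{-2}$ of $\Delta$. The total excluded fraction is at most
$CQ^{n+1}\gamma\delta^{-2}=C\delta$.
\end{proof}

\subsection{Horizontal estimates}

Let $p_1$ be a point such that $\partial h(p_1)$ is good. Then $|p_1-p_0|\le\delta/8$. Let $c$ be any class with
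\begin{equation}\label{near}
|c-p_1|\le(C_0+4D)\sqrt\e .
\end{equation}
The function $\tau\mapsto k\cdot\tom(c+\tau k')$ has derivative at least $|k'|^2/(2D)$. We can therefore write
\[
c=a+\tau k',\qquad a\in\Gamma_k,\qquad |\tau k'|\le C\sqrt\e .
\]
It follows that $|a-p_0|\le\delta/4$. Since $CQ\sqrt\e\le\gamma$, it also follows that
\begin{equation}\label{dioph}
|l\cdot\tom(a)|\ge\gamma\qquad\text{for all }l\notin\Z k\text{ with }|l|\le Q .
\end{equation}
Let $u$ be a weak KAM solution at $c$. We put
\[
v=u+\tau s,\qquad E=\alpha(c)+\tau k_t .
\]
The function $v$ is multivalued on $\T^{n+1}$ and single valued on $\Sigma$. Almost everywhere,
\begin{equation}\label{hjv}
\partial_tv+G(x,a+\partial_\theta v)=E,\qquad |\partial_\theta v|\le C\sqrt\e .
\end{equation}
We shall also use the expansion
\begin{equation}\label{taylor}
\begin{gathered}
G(x,a+y)=h(a)+\partial h(a)\cdot y+P(x,a)+R(x,y),\\
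-\e|y|\le R(x,y)\le D|y|^2+\e|y| .
\end{gathered}
\end{equation}

Fix a smooth even function $\phi:\R^{n+1}\to[0,1]$ supported in the unit ball, with $\phi(0)=1$. Let $F_Q$ be the
Fourier multiplier $\phi(l/Q)$ on $\T^{n+1}$. It is the convolution with a rescaled Schwartz function, so that
\[
|f-F_Qf|_0\le C\operatorname{Lip}(f)/Q,\qquad \operatorname{Lip}(F_Qf)\le C\operatorname{Lip}(f).
\]

The first lemma says that $v$ is almost a function of the slow angle.

\begin{lem}\label{slow}
We have $E\ge h(a)+\max Z(\cdot,a)-C\e^{3/2}$. Moreover, there is a $C\sqrt\e$-Lipschitz function $V(s)$ such that
\[
|v-V(s)|\le C\delta^5\sqrt\e .
\]
\end{lem}

\begin{proof}
Since $k\cdot\tom(a)=0$, formulas \eqref{hjv} and \eqref{taylor} give
\[
\tom(a)\cdot\partial_xu=E-h(a)-P(x,a)-R,\qquad -C\e^{3/2}\le R\le C\e .
\]
The vector $\tom(a)$ is tangent to the tori $\{k\cdot x=s\}$. Hence the left side has average zero on almost all of
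them. Averaging gives the first claim, and also $|E-h(a)|\le C\e$.

Consequently $|\tom(a)\cdot\partial_xu|\le C\e$, and $u$ is $C\sqrt\e$-Lipschitz in all the variables. By \eqref{dioph},
the Fourier coefficients of $u$ with $l\notin\Z k$ and $|l|\le Q$ are bounded by $C\e/\gamma$. Let $U(s)$ be the
average of $F_Qu$ on $\{k\cdot x=s\}$. It is $C\sqrt\e$-Lipschitz, and
\[
|u-U(s)|\le C\sqrt\e/Q+CQ^{n+1}\e/\gamma\le C\delta^5\sqrt\e .
\]
We take $V(s)=U(s)+\tau s$.
\end{proof}

The second lemma provides strict subsolutions on the slab.

\begin{lem}\label{strict}
There is a smooth function $S$ on $\T^{n+1}$ with $|S|_1\le C\delta^7\sqrt\e$ and the following property. If
$|\sigma k'|\le\delta\sqrt\e$, then $w=S+\sigma s$ satisfies
\[
\partial_tw+G(x,a+\partial_\theta w)\le E-\delta\e/4\qquad\text{on }\Sigma .
\]
\end{lem}

\begin{proof}
Put
\[
S=-\sum_{l\notin\Z k}\frac{\phi(l/Q)\,P_l(a)}{2\pi i\,l\cdot\tom(a)}\,e^{2\pi il\cdot x}.
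\]
By \eqref{dioph}, $|S|_1\le CQ^{n+2}\e/\gamma=C\delta^{-10n-18}\e\le C\delta^7\sqrt\e$.

The function $\tom(a)\cdot\partial_xS+F_QP(\cdot,a)$ is the average of $F_QP(\cdot,a)$ over the tori $\{k\cdot x=s\}$. Hence
\[
|\tom(a)\cdot\partial_xS+P(x,a)-Z(s,a)|\le C\e/Q .
\]
Since $|\partial_\theta w|\le C\delta\sqrt\e$, formula \eqref{taylor} gives
\[
\partial_tw+G(x,a+\partial_\theta w)\le h(a)+Z(s,a)+C\delta^2\e .
\]
We conclude by \eqref{slab} and the first claim of Lemma \ref{slow}.
\end{proof}

\subsection{Construction of a corner}

Let $\omega_1=\partial h(p_1)$ be good and rational, and let $c\in\partial\beta(\omega_1)$. Then $c$ minimizes
$\alpha(c)-\omega_1\cdot c$. Since $|\alpha-h|\le\e$, we get $|c-p_1|\le\sqrt{8D\e}$, so \eqref{near} holds. We keep the notations
above, and we put
\[
\sigma=\delta\sqrt\e/|k'|,\qquad j=\sigma\delta/8 .
\]
Note that $j\ge\delta^3\sqrt\e/8$, which is much larger than the error $C\delta^5\sqrt\e$ of Lemma \ref{slow}.

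Suppose first that $V(s_+)\ge V(s_-)$. The function $-\sigma s$ decreases by $2j$ across the slab. We can therefore
choose the constant in $w=S-\sigma s+\mathrm{const}$ so that
\[
w>v\quad\text{on }\{s=s_-\},\qquad w<v-j\quad\text{on }\{s=s_+\}.
\]
On $\Sigma$, define
\[
\hat v=\min\big\{v,\ \max\{w,\,v-j\}\big\}.
\]
This function equals $v$ near $\{s=s_-\}$ and $v-j$ near $\{s=s_+\}$. We extend it by $v-j$ for $s_+\le s\le s_-+1$.
Then $\hat v-(\tau-j)s$ is a Lipschitz function on $\T^{n+1}$.

Almost everywhere, the differential of $\hat v$ equals that of $v$ or, in $\Sigma$, that of $w$. By \eqref{hjv} and
Lemma \ref{strict}, we have $\partial_t\hat v+G(x,a+\partial_\theta\hat v)\le E$ almost everywhere. So [K2] gives
\[
\alpha(c-jk')+(\tau-j)k_t\le E=\alpha(c)+\tau k_t .
\]
Since $\omega_1\cdot k'=-k_t$, this inequality says that $c-jk'$ also minimizes $\alpha(c)-\omega_1\cdot c$. Hence the segment
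from $c$ to $c-jk'$ lies in $\partial\beta(\omega_1)$.

If $V(s_+)<V(s_-)$, we use instead
\[
w=S+\sigma s+\mathrm{const},\qquad \hat v=\max\big\{v,\ \min\{w,\,v+j\}\big\},
\]
and obtain the segment from $c$ to $c+jk'$. In both cases the segment is contained in $W$ and has length
$\delta^2\sqrt\e/8$. This proves the estimate on $\ell(G,W)$.

\subsection{An open set without minimizing measures}

Let $O$ be the set of points $(x,p)$ such that $|k\cdot x-s_0|<\delta/16$ and
\[
\partial h(p)=\omega_1+y\,k'/|k'|,\qquad \omega_1\text{ good},\quad |y|<\delta^3\sqrt\e .
\]
It is open and contained in $\T^{n+1}\times W$. By Lemma \ref{good}, its volume is at least
$C^{-1}\delta^{n+3}\sqrt\e$. It remains to check that $O$ meets no Mather set.

Suppose that a point of $O$ belongs to $\cM_c$, and let $\partial h(p_1)=\omega_1$ be the corresponding good frequency. By
Lemma \ref{vertical}, $c$ satisfies \eqref{near}. We follow the orbit of this point during the time
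$T=\delta^3/\sqrt\e$. Since $|\dot p|\le\e$, we have $|p-p_1|\le C\delta^3\sqrt\e$ during that time. As $p_1\in\Gamma_k$,
\[
|\dot s|\le|k'|\,\big(2D|p-p_1|+\e\big)\le C\delta^2\sqrt\e .
\]
So $s$ changes by at most $C\delta^5$, and the orbit stays over $\Sigma$.

By [K3], $\frac d{dt}v=L-a\cdot\dot\theta+E$ along the orbit. The Fenchel inequality at the momentum $a+\partial_\theta S$ and
Lemma \ref{strict} with $\sigma=0$ give
\[
\frac d{dt}(v-S)\ge E-\partial_tS-G(x,a+\partial_\theta S)\ge\delta\e/4 .
\]
Thus $v-S$ increases by at least $\delta^4\sqrt\e/4$. On the other hand, Lemma \ref{slow} and the bound on $S$ show that
$v-S$ changes by at most $C\delta^5\sqrt\e$. This contradiction ends the proof of Theorem \ref{loc}.\qed

\section{Normal forms}\label{sec:nf}

We fix $m\ge5$ and $\nu\in(0,1]$. For $G\in\cH$ we put
\[
\mu(G,\Omega)=\min\{\ell(G,\Omega),\cV(G,\Omega)\},\qquad M_s(G)=1+|G-H_0|_s .
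\]
In this section $s$ denotes an order of differentiation. The standard inequalities [T1]--[T4] are recalled in
Appendix \ref{tame}.

We choose $\kappa>0$ so small that
\begin{equation}\label{kappa}
\kappa\big(1+(n+4)b\big)\le1,\qquad \frac{2(1-\kappa)}{1-\kappa+2\kappa(n+4)^2}\ge2-\nu .
\end{equation}
To a small number $\e>0$ we associate
\[
N=\e^{-\kappa},\qquad \delta=N^{-(n+4)} .
\]
The first condition in \eqref{kappa} means that $N\e\le\delta^b$. It implies $N^{4n+20}\e\le1$.

Next we choose an integer $q>m+1$, depending only on $n$, $m$ and $\nu$, so large that the following hold for small
$\e$:
\begin{enumerate}
\item[(a)] $N^{n+5-q}\e^{-(n+5)}\le\e^2$;
\item[(b)] if $|f|_q\le\e^{-2(n+5)}$ and $|f|_0\le\e$, then $|f|_m\le N\e$;
\item[(c)] if $|f|_q\le\e^{-2(n+5)}$ and $|f|_0\le\e^{3/4}$, then $|f|_{m+1}\le\e^{1/2}$.
\end{enumerate}
For (b) and (c) this is possible by the interpolation inequality [T1].

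\begin{prop}[Normal form]\label{step}
There is a constant $C_*$ with the following property. Let $\Omega\subset B$ be open, let $0<\rho<1$, and let $G=h+P$
satisfy
\[
|G-H_0|_5\le\frac1{8D},\qquad |P|_0\le\e,\qquad M_q(G)\le\e^{-(n+5)},\qquad C_*\rho^{-2q}\le N .
\]
Then $|P|_m\le N\e$. If in addition
\begin{equation}\label{go}
\mu(G,\Omega)<\delta^{n+4}\sqrt{N\e},
\end{equation}
then there are a function $\chi$ supported in $\{|p|\le3\}$, with time-one map $\Phi$, and a Hamiltonian
$G_+=h_++P_+\in\cH$ such that:
\begin{enumerate}
\item $G^\Phi=G_+$ over $\Omega_{4\rho}$, and $\mu(G_+,\Omega_{4\rho})\le\mu(G,\Omega)$;
\item $|P_+|_0\le\e/N$;
\item $M_s(G_+)+|\chi|_{s+1}\le C_s\,\rho^{-2s}N^{n+4}M_s(G)$ for every $s\ge5$, and $C_q\le C_*$;
\item $|\chi|_0$ and $|G_+-G|_0$ are at most $\e^{3/4}$, while $|\chi|_{m+1}$ and $|G_+-G|_m$ are at most $\e^{1/2}$.
\end{enumerate}
If $G$ is autonomous, so are $\chi$ and $G_+$.
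\end{prop}

Taking $C_*$ large makes $\e$ small and lets us absorb any factor $C\rho^{-2q}$ into $N$. We do this without further
comment. The bound $|P|_m\le N\e$ is (b). We now assume \eqref{go} and write $M_s$ for $M_s(G)$.

\subsection{Solving the cohomological equation across the resonances}

Apply Theorem \ref{loc} with $N\e$ in place of $\e$. Since $\delta\le\rho$ and $N\le1/\delta$, assumption \eqref{go} gives
\begin{equation}\label{small}
|P_k(p)|\le\delta N\e=N^{-n-3}\e\qquad\text{for }p\in\Gamma_k\cap\Omega_\rho,\quad 0<|k|\le N .
\end{equation}
This is the only place where Section \ref{sec:loc} is used.

Let $\psi(p)\in[0,1]$ be supported in $\Omega_\rho$ and equal to $1$ on $\Omega_{2\rho}$, with $|\psi|_s\le C_s\rho^{-s}$. Then
\[
|\psi P|_3\le N^2\e,\qquad |\psi P|_s\le C_s\rho^{-s}M_s .
\]
We take the frequency as a coordinate by setting $F(x,\partial h(p))=\psi(p)P(x,p)$. Let $F_k(\omega)$ be the Fourier
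coefficients of $F$. Note that $F_0=0$.

For $k'\ne0$, let $\pi_k$ be the orthogonal projection onto the hyperplane $\{k'\cdot\omega+k_t=0\}$, and put
\[
X_k(\omega)=\frac1{|k'|^2}\int_0^1k'\cdot\partial F_k\big(\pi_k\omega+\lambda(\omega-\pi_k\omega)\big)\,d\lambda .
\]
Then
\begin{equation}\label{divide}
(k'\cdot\omega+k_t)\,X_k(\omega)=F_k(\omega)-F_k(\pi_k\omega).
\end{equation}
By \eqref{small} and the choice of $\psi$, we have $|F_k(\pi_k\omega)|\le N^{-n-3}\e$ for \emph{all} $\omega$ when $|k|\le N$. For
$k'=0$ and $k_t\ne0$ we put $X_k=F_k/k_t$.

Define
\[
X(x,\omega)=\frac1{2\pi i}\sum_{0<|k|\le N}X_k(\omega)\,e^{2\pi ik\cdot x},\qquad \chi^0(x,p)=X(x,\partial h(p)).
\]
The affine maps in the definition of $X_k$ have linear parts of norm at most one. Each term of the sum therefore
has $C^s$ norm at most $C_s|F|_{s+1}$, and $|X|_s\le C_sN^{n+1}|F|_{s+1}$. We apply [T2] to $\partial h$ and its inverse,
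and use that $|\psi P|_1$ and $|X|_1$ are at most $1$. This gives
\begin{equation}\label{chi0}
|\chi^0|_2\le N^{n+4}\e,\qquad |\chi^0|_s\le C_s\,\rho^{-s-1}N^{n+1}M_{s+2}.
\end{equation}

To recover the lost derivatives, let $S_N$ be the smoothing operator of [T4]. Let $\psi_0(p)$ be a fixed cutoff which
equals $1$ on $2B$ and is supported in $3B$. We set $\chi=\psi_0\,S_N\chi^0$. By \eqref{chi0} at order $s-2$,
\begin{equation}\label{chi}
|\chi|_2\le CN^{n+4}\e,\qquad |\chi|_{s+1}\le C_s\,\rho^{-s}N^{n+4}M_s .
\end{equation}
By [T4] and (a), we also have on $\T^{n+1}\times B$
\[
|\partial_x(\chi-\chi^0)|\le CN^{3-q}|\chi^0|_{q-2}\le\e^2 .
\]
The harmonics of $\psi P$ with $|k|>N$ contribute at most $CN^{n+1-q}|\psi P|_q\le\e^2$. Summing \eqref{divide} over the
$O(N^{n+1})$ remaining harmonics, we obtain
\begin{equation}\label{cohom}
|\psi P-\tom\cdot\partial_x\chi|\le CN^{-2}\e\qquad\text{on }\T^{n+1}\times B .
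\end{equation}

\subsection{The new Hamiltonian}

Let $\Phi^\lambda$ be the flow of $\chi$, and let $\tilde G=G^\Phi$. We have
\[
\tilde G=G+\int_0^1g\circ\Phi^\lambda\,d\lambda,\qquad
g=-\tom\cdot\partial_x\chi+\partial_\theta P\cdot\partial_p\chi-\partial_pP\cdot\partial_\theta\chi .
\]
Here $|g|_1\le C|\chi|_2$ and $|\Phi^\lambda-\mathrm{id}|_0\le C|\chi|_1$. Hence $|\tilde G-G|_0\le CN^{n+4}\e$. Over $\Omega_{2\rho}$,
where $\psi=1$, the estimates \eqref{chi} and \eqref{cohom} give
\begin{equation}\label{gain}
|\tilde G-h|\le CN^{-2}\e+C(N^{n+4}\e)^2\le CN^{-2}\e .
\end{equation}
For the high norms we write
\[
\tilde G-H_0=(G-H_0)\circ\Phi+(H_0\circ\Phi-H_0)-\int_0^1\partial_t\chi\circ\Phi^\lambda\,d\lambda .
\]
By [T2] and [T3], $M_s(\tilde G)\le C_s(M_s+|\chi|_{s+1})$.

Let $\psi_1(p)\in[0,1]$ be supported in $\Omega_{2\rho}$ and equal to $1$ on $\Omega_{3\rho}$, with $|\psi_1|_s\le C_s\rho^{-s}$. We
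define
\[
G_+=h+\psi_1\,(\tilde G-h).
\]
Statement 2 follows from \eqref{gain}, and statement 3 from \eqref{chi}. The $C^0$ bounds of statement 4 follow from
\eqref{chi} and \eqref{gain}. The other bounds of statement 4 follow from (c), which also gives
$|\tilde G-G|_m\le\e^{1/2}$. In particular, $\tilde G$ and $G_+$ belong to $\cH$, and each of them is $C\e^{1/2}$-close in $C^2$ to
its own average.

It remains to prove statement 1. We have $G_+=\tilde G$ over $\Omega_{3\rho}$, and $C\e^{1/4}\le\rho$. By Lemma \ref{local} and
\eqref{inv}, over $\Omega_{4\rho}$ the function $\alpha_{G_+}$ coincides with $\alpha_G$, and the set $\cM(G_+)$ coincides with
$\Phi^{-1}(\cM(G))$. The map $\Phi$ preserves the volume and sends $\T^{n+1}\times\Omega_{4\rho}$ into $\T^{n+1}\times\Omega$. So
neither $\ell$ nor $\cV$ increases.

The construction introduces no time dependence if $G$ has none. This proves Proposition \ref{step}.\qed

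\subsection{Proof of Theorems \ref{main} and \ref{quant}}

We may assume $H_1\ne0$. Fix an integer $r\ge4q/\kappa$, and put
\[
\e_0=2|H_1|_r,\qquad N_j=\e_j^{-\kappa},\qquad \e_{j+1}=\e_j/N_j=\e_j^{1+\kappa},\qquad \rho_j=2^{-j}\rho/8 .
\]
The sequence $N_j$ grows faster than any geometric sequence, and $\e_0\le2\e_*\rho^r$. Hence, if $\e_*$ is small enough,
\[
C_*\rho_j^{-2q}\le N_j\quad\text{for all }j,\qquad \sum_j\e_j^{1/2}\le2\e_0^{1/2}\le\frac1{16D}.
\]

We start from $G_0=H$ and $\Omega^0=\Omega$. As long as \eqref{go} holds, we apply Proposition \ref{step} to
$(G_j,\Omega^j,\rho_j,\e_j)$. This produces $\chi_j$, $\Phi_j$, $G_{j+1}$ and $\Omega^{j+1}=(\Omega^j)_{4\rho_j}$.

The hypotheses of the proposition are reproduced at each step. Statement 4 keeps $|G_j-H_0|_5\le1/(8D)$. Statement 2
gives the bound $\e_{j+1}$ on the new perturbation. Statement 3 gives
\[
M_q(G_{j+1})\le N_j^{n+5}\e_j^{-(n+5)}=\e_{j+1}^{-(n+5)} .
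\]
All the sets $\Omega^j$ contain $\Omega_\rho$. The map $\Psi_j=\Phi_0\circ\dots\circ\Phi_{j-1}$ satisfies
\[
H^{\Psi_j}=G_j\ \text{ over }\Omega^j,\qquad |\Psi_j-\mathrm{id}|_m\le C\e_0^{1/2}\le|H_1|_r^{1/3} .
\]
Finally, $\mu(G_j,\Omega^j)\le\mu$, where $\mu=\mu(H,\Omega)$.

Suppose that the process stops at step $j$. Then \eqref{go} fails, so that
\[
\e_j^{\,1-\kappa+2\kappa(n+4)^2}\le\mu^2 .
\]
The distance in $C^m$ from $G_j$ to its average $h_j$ is at most $N_j\e_j=\e_j^{1-\kappa}$. By \eqref{kappa}, this is at most
$\mu^{2-\nu}$. We take $\Psi=\Psi_j$ and $h=h_j$.

Suppose now that the process never stops, which is necessarily the case if $\mu=0$. Fix any $s\ge5$. For all large $j$
we have $C_s\rho_j^{-2s}\le N_j$. So statement 3 gives
\[
M_s(G_j)+|\chi_j|_{s+1}\le K_s\,\e_j^{-2(n+5)}\qquad\text{for all }j .
\]
The constant $K_s$ depends on $H_1$ and $\rho$, but the exponent does not depend on $s$. We interpolate with the $C^0$
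bounds of statement 4, taking $s$ large. For each $i$ we find that $|\chi_j|_i$ and $|G_{j+1}-G_j|_i$ are
$O(\e_j^{1/2})$.

Therefore $\Psi_j$, together with its extension to the variable $e$, converges in $C^\infty$ to a change of variables
$\Psi$. The Hamiltonians $G_j$ converge in $C^\infty$ as well. Their limit is a function $h(p)$, because
$|G_j-h_j|_0\le\e_j$. We have $H^\Psi=h$ over $\Omega_\rho$.

This proves Theorem \ref{quant} and, with $m=5$ and $\nu=1$, Theorem \ref{main}.\qed

\section{Geodesic flows and KAM tori}\label{sec:appl}

\subsection{Proof of Corollary \ref{metric}}

Let $H_0=\frac12|p|^2_{g_0}$, where $g_0$ is the flat metric, and let $H=\frac12|p|_g^2$. The $\beta$-function of $H$ is half
the square of the stable norm. By homogeneity, it is differentiable at every rational vector.

Put $G=H_0+\psi_0\,(H-H_0)$, where $\psi_0$ is the cutoff used in Section \ref{sec:nf}. If $g$ is $C^r$-close to $g_0$, Lemma
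\ref{local} gives $\alpha_G=\alpha_H$ on $B$. Hence $\ell(G,B)=0$.

By Theorem \ref{main}, a neighborhood of the zero section is foliated by invariant Lagrangian tori. They are graphs,
since $\Psi$ is $C^1$-close to the identity. An orbit on an invariant Lagrangian graph minimizes the action in the
universal cover. By homogeneity, every geodesic of $g$ is minimizing in the universal cover. Thus $g$ has no conjugate
points. By \cite{BI}, a Riemannian torus without conjugate points is flat.\qed

\subsection{Proof of Theorem \ref{kam}}

Assume that $\beta$ is differentiable at all rational vectors near $\omega_0$.

We first translate the torus to the zero section. We then apply the cotangent lift of a time-periodic diffeomorphism
of $\T^n$, homotopic to the identity, which linearizes the flow on the torus. These operations preserve the Tonelli
property and the rotation vectors, and they change $\beta$ by an affine function. We may thus assume that
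\[
H=\omega_0\cdot p+\tfrac12\langle\mathsf B(x)p,p\rangle+O(|p|^3),\qquad \mathsf B>0 .
\]
Let $r$ be as in Theorem \ref{main}. Since $(\omega_0,1)$ is Diophantine, the Birkhoff normal form gives a Hamiltonian change
of variables $\Psi_0$ which fixes the zero section and satisfies
\[
H^{\Psi_0}=H_0(p)+O(|p|^{2r+1})\qquad\text{near }p=0 .
\]
The Hessian $\partial^2H_0(0)$ is the average of $\mathsf B$. We can therefore extend $H_0$ to $\R^n$ so that it satisfies our
standing assumptions.

Let $\zeta$ be a cutoff equal to $1$ on $4B$ and supported in $5B$. Put
\[
G_\rho=H_0+\zeta(p/\rho)\,\big(H^{\Psi_0}-H_0\big).
\]
Then $|G_\rho-H_0|_r=O(\rho^{r+1})$.

Fix a small $\rho_1$. The zero section is a KAM torus of both $H$ and $G_{\rho_1}$, so it is their Ma\~n\'e set at $c=0$. The
Ma\~n\'e set contains the Mather set and is upper semicontinuous in $c$ \cite{Be1}. Hence, for $c$ near $0$, the Mather sets of
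both Hamiltonians lie in a neighborhood of the zero section in which $\Psi_0$ conjugates them. It follows that
$\alpha_H=\alpha_{G_{\rho_1}}$ near $0$. By Lemma \ref{local}, $\alpha_{G_\rho}=\alpha_H$ on $2\rho B$ for all small $\rho$.

The torus is uniquely ergodic, so $\alpha_H$ is differentiable at $0$, with differential $\omega_0$. Its subgradients on $2\rho B$
are then close to $\omega_0$, and our assumption gives $\ell(G_\rho,2\rho B)=0$.

For small $\rho$, Theorem \ref{main} applies to $G_\rho$ with $\Omega=2\rho B$. It gives a change of variables $\Psi$ with
$|\Psi-\mathrm{id}|_5=o(\rho)$. Then $\Psi_0\circ\Psi$, restricted to $\T^{n+1}\times\rho B$, is an action-angle chart around the torus.

If $H$ is autonomous, its flow on the torus commutes with a minimal rotation, so it is linear in the same coordinates.
All the changes of variables above can then be taken autonomous.\qed

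\subsection{Proof of Corollary \ref{noconj}}

We use the following results of \cite{AABZ}, which hold for smooth autonomous Tonelli Hamiltonians on $T^*\T^n$ without
conjugate points.
\begin{itemize}
\item The space $T^*\T^n$ is continuously foliated by invariant Lipschitz Lagrangian graphs $\mathcal G_c$, one in each
cohomology class $c$.
\item For each $T>0$ and $z\in\Z^n$, some leaf is filled with $T$-periodic orbits in the homotopy class $z$.
\item Each such leaf is a limit of smooth leaves on which, for some $T'>0$, the time-$T'$ map is smoothly conjugate to a
Diophantine rotation.
\end{itemize}

If $c$ and $c'$ belong to $\partial\beta(\omega)$, a measure realizing $\beta(\omega)$ is minimizing for both classes. By [K3] it is
carried by both $\mathcal G_c$ and $\mathcal G_{c'}$, so $c=c'$. Hence $\beta$ is $C^1$.

Its differential maps $\R^n$ continuously onto $\R^n$. The classes $\partial\beta(z/T)$ are therefore dense. So the periodic
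leaves are dense, and the Diophantine leaves are dense too. After a linear change of time, Theorem \ref{kam} provides an
action-angle chart around each Diophantine leaf.\qed

\appendix

\section{Tame estimates}\label{tame}

The following inequalities are standard; see \cite[Appendix A]{Ho} and \cite{Ha}. They hold for smooth functions with
bounded derivatives on $\T^{n+1}\times\R^n$.
\begin{enumerate}
\item[{[T1]}] For $0\le i\le s$, we have $|f|_i\le C_s|f|_0^{1-i/s}|f|_s^{i/s}$.
\item[{[T2]}] If $|d\varphi|_0\le C$, then $|f\circ\varphi|_s\le C_s(|f|_s+|f|_1|d\varphi|_{s-1})$. If moreover $\varphi$ is a diffeomorphism
with $|d\varphi^{-1}|_0\le C$, then $|d\varphi^{-1}|_{s-1}\le C_s(1+|d\varphi|_{s-1})$.
\item[{[T3]}] If $|\chi|_2\le1$, the flow of $\chi$ satisfies $|\Phi^\lambda-\mathrm{id}|_s\le C_s|\chi|_{s+1}$ for $0\le\lambda\le1$.
\item[{[T4]}] There are convolution operators $S_N$, $N\ge1$, such that $|S_Nf|_{s+i}\le C_{s,i}N^i|f|_s$ and, for $s\ge1$,
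$|f-S_Nf|_1\le C_sN^{1-s}|f|_s$.
\end{enumerate}

\end{document}
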